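# Relaxed locally decodable codes are shorter than locally decodable codes: binary codes and every query complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relaxed locally decodable codes (RLDCs) were introduced in 2004 in order to obtain codes shorter than locally decodable codes (LDCs). That they are in fact shorter has been proved only for three queries over a large constant alphabet. We prove it for binary codes. For all large constants $q$ we construct binary linear $q$-query RLDCs with error $1/3$, decoding radius $1/4$ and length $k^{1+4.34/q}$. We also show that every binary $q$-query LDC with error $1/3$ and radius $1/10$ has length at least $k^{1+4.99/q}$. Over constant-size alphabets we obtain a separation for every $q\ge2$, against LDCs of every constant radius. For symbols of $k^{o(1)}$ bits we match the known lower bound for nonadaptive RLDCs including its leading constant: the optimal length at error $1/3$ is $k^{1+(2/3+o(1))/q}$.

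## 1. Introduction

Let $C:\{0,1\}^k\to\Sigma^n$ be a code. A decoder $D$ receives $i\in[k]$ and makes at most $q$ possibly adaptive queries to a word $w$.

- $C$ is a **$(q,\delta,s)$-LDC** if $\Pr[D^w(i)\ne x_i]\le s$ whenever $w$ is within relative distance $\delta$ of $C(x)$.
- $C$ is a **$(q,\delta,s)$-RLDC** if $D^{C(x)}(i)=x_i$ always, and $\Pr[D^w(i)\notin\{x_i,\bot\}]\le s$ whenever $w$ is within relative distance $\delta$ of $C(x)$.

We call $\delta$ the radius and $s$ the error. The parameters $q,\delta,s$ are constants, and $k\to\infty$.

### Previous results

Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan [BGHSV06] constructed binary RLDCs of length $k^{1+O(1/q)}$ (see also [AS21, Gol24]). They asked whether RLDCs can be proved shorter than LDCs. The constant in their exponent is very large, whereas the best lower bound for LDCs is $k^{1+2/(q-2)-o(1)}$ [KT00, KdW04, AGKM23, BHKL25, JM25].

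An RLDC of length $k^{1+o(1)}$ would have answered the question, but Gur and Lachish [GL19] proved that none exists. Their bound was improved in [DGL23], and then to $k^{1+\Omega(1/q)}$ by Goldberg, Gur and Saraogi [GGS25, GGS26]. A separation by these methods therefore depends on the constants in the exponents.

Gur, Minzer, Weissenberg and Zheng [GMWZ25] gave the first separation. They constructed 3-query RLDCs of length $\tilde O(k^2)$ over a large constant alphabet, while 3-query LDCs need length $\tilde\Omega(k^3)$. To our knowledge, no length separation was known for any $q>3$ (see [CLM26]), or for binary codes with error below $1/2$ and any $q$.

For binary codes the known results mostly point the other way. Two-query RLDCs yield LDCs [BBC+23], and linear three-query RLDCs are LDCs [GKMM25]. The latter paper also gives a 15-query RLDC that is not an LDC, but its length is superpolynomial.

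### New results

**Theorem 1 (binary RLDCs).** Let $s\in(1/4,1/2)$ and $\eta>0$. For every sufficiently large $q$, and all large $k$, there is a binary linear $(q,1/4,s)$-RLDC with a nonadaptive decoder and length
$$n\le k^{1+(7-8s+\eta)/q}.$$

**Theorem 2 (binary LDCs at fixed radius).** Let $\delta\in(0,1/4]$, $s<1/2$ and $\eta>0$. For every sufficiently large $q$, and all large $k$:

(a) Every binary $(q,\delta,s)$-LDC has $n\ge k^{1+(\kappa(\delta)-\eta)/q}$, where
$$\kappa(\delta)=\frac1{\frac12-\sqrt{\delta(1-\delta)}}.$$

(b) Every binary linear $(q,\delta,s)$-LDC has $n\ge k^{1+(4-\eta)/q}$.

We have $7-8/3=13/3$, $\kappa(0.08)>4.37$ and $\kappa(0.1)=5$. This gives the main result.

**Corollary 3 (binary separation).** In each of the following settings, for every sufficiently large $q$, binary linear $(q,\delta,s)$-RLDCs are shorter by a factor $k^{\Omega(1/q)}$ than the stated competitors.

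(a) For $s=1/3$ and every $\delta\in[0.08,1/4)$: all binary $(q,\delta,s)$-LDCs, including nonlinear codes with adaptive decoders.

(b) For every $s\in(3/8,1/2)$ and every $\delta\in(0,1/4)$: all binary linear $(q,\delta,s)$-LDCs.

LDCs with these parameters do exist, for example the Hadamard code with majority decoding.

Over larger alphabets we need no condition on the radius, and $q$ need not be large.

**Theorem 4 (constant alphabets).** For each row below there are a constant-size alphabet and a constant $\delta>0$ for which $(q,\delta,s)$-RLDCs of the stated length exist.

| | Queries | Error | Length |
|---|---|---|---|
| (a) | $q=2$ | $s=1/3$ | $\exp(k^{o(1)})$ |
| (b) | odd $q\ge3$ | any $s>0$ | $k^{1+2/(q-1)+o(1)}$ |
| (c) | even $q\ge4$ | any $s>2/(q+2)$ | $k^{1+2/q+o(1)}$ |
| (d) | $q\ge4$ | any $s\in(0,1)$ | $k^{1+1/d+o(1)}$, with $d=\lceil(\lfloor q/2\rfloor-1)/(1-s)\rceil-1$ |

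Over any constant alphabet, LDCs with any constant radius and any error below $1/2$ need length $\exp(\Omega(k))$ for $q=2$, and $k^{1+2/(q-2)-o(1)}$ for $q\ge3$.

Thus there is a separation for every $q\ge2$. It holds at error $1/3$, except that for $q=4$ we need error slightly above $1/3$. The case $q=3$ is due to [GMWZ25], with a better lower-order factor. At error $1/3$, row (d) gives exponent $1+(4/3+o(1))/q$.

**Theorem 5 (long symbols).** For $q\ge3$ and $s\in(0,1)$, there are nonadaptive $(q,\Omega(1),s)$-RLDCs with symbols of $k^{o(1)}$ bits and length $k^{1+1/d+o(1)}$, where $d=\lceil(q-2)/(1-s)\rceil-1$.

By [GGS25, Theorem 1], every nonadaptive RLDC with these parameters has $n\ge k^{1+1/\lceil q/(1-s)\rceil-o(1)}$. So the optimal exponent in this setting is
$$1+\frac{1-s}{q}+O(1/q^2).$$

**Scope.** Corollary 3 compares codes at the same fixed radius. We do not separate binary RLDCs from nonlinear LDCs of arbitrarily small radius.

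We use the now standard two-condition definition of RLDCs. The papers [BGHSV06, GL19] also list a "success rate" condition. It can be added to Theorems 4 and 5 (Remark 8). Adding it reduces the radius to $O(1/q)$, so we do not claim it in Corollary 3.

### Method and credit

As in [BGHSV06], the decoder passes through $d$ levels, and the length is $k^{1+1/d+o(1)}$. Previous constructions run a full proof of proximity at every level. We instead pass one short claim from each level to the next, in the style of the sum-check protocol [LFKN92]. A level then costs one long symbol, two constant-size symbols, or three bits.

The two-symbol step is a form of decodable PCP [MR10, DH13], a tool also used in [GMWZ25]. We need only a polynomial-size version, which we prove by an argument in the spirit of Feige and Kilian [FK00]. The binary step uses Håstad's Fourier method [Hås01] and the query sharing of [ST00], applied to parity checks that telescope across many levels.

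Theorem 2(a) is a classical version of van Dam's quantum oracle interrogation [vD98], extended to adaptive decoders.

## 2. Cited results

**Fact L** ([KdW04] for even $t$; [AGKM23, BHKL25, JM25] for odd $t$). Fix $\delta>0$ and $s<1/2$. A binary $(t,\delta,s)$-LDC has $n\ge2^{\Omega(k)}$ if $t=2$, and $n\ge k^{1+2/(t-2)-o(1)}$ if $t\ge3$ is constant.

**Fact P** (linear PCPs of proximity; [BGHSV06, Theorem 3.3 and Section 8.4], with repetition). Fix $\rho,\varepsilon\in(0,1/2)$. Let $\mathcal V\subseteq\mathbb F_2^N$ be the set of inputs on which all outputs of a circuit of $S\ge N$ parity gates vanish, where $S$ is sufficiently large. There are a linear map $\pi:\mathcal V\to\mathbb F_2^{S^{1+o(1)}}$ and a nonadaptive verifier such that:

- The verifier uses $O_{\rho,\varepsilon}(\log S)$ random bits and makes $O(\rho^{-1}\log(1/\varepsilon))$ queries.
- It always accepts $(v,\pi(v))$ for $v\in\mathcal V$.
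- If $v$ is $\rho$-far from $\mathcal V$, it accepts $(v,\pi')$ with probability at most $\varepsilon$, for every $\pi'$.

Theorem 4(a) also uses Efremenko's binary linear 3-query LDC of length $\exp(k^{o(1)})$ [Efr12].

## 3. Lower bounds for LDCs

Let $\Sigma=\mathbb F_2^b$. A *$t$-parity* is a function $w\mapsto(-1)^{\sum_{j\in T}\chi_j(w_j)}$, where $|T|\le t$ and each $\chi_j:\Sigma\to\mathbb F_2$ is linear.

**Lemma 6.** Let $t,M,\gamma,\delta,b$ be positive constants. Suppose that for each $i$ there is a real combination $Q_i$ of $t$-parities, with coefficients of total absolute value at most $M$, such that
$$(-1)^{x_i}Q_i(w)\ge\gamma\quad\text{whenever $w$ is $\delta$-close to $C(x)$.}$$
Then $n$ obeys the bound of Fact L for $t$ queries.

*Proof.* The *load* of a coordinate is the total absolute value of the coefficients of the terms involving it. The loads sum to at most $tM$, so at most $\delta n$ coordinates have load above $tM/(\delta n)$. Substitute $0$ for those coordinates. The resulting combination $Q_i'$ has all loads at most $tM/(\delta n)$, and $(-1)^{x_i}Q_i'(C(x))\ge\gamma$ for all $x$.

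Encode each symbol of $C$ by the Hadamard code. This gives a binary code of length $2^bn$. To decode, choose each term of $Q_i'$ with probability $|\text{coefficient}|/M$. Evaluate its parity with $t$ queries, multiply by the sign of the coefficient, and use this as the guess for $(-1)^{x_i}$. With the remaining probability, guess at random.

On a codeword the guess is correct with probability at least $1/2+\gamma/(2M)$. Each bit is read with probability at most $t/(\delta n)$. So after $\gamma\delta n/(4tM)$ corruptions, the success probability is still at least $1/2+\gamma/(4M)$. Now apply Fact L. ∎

This proves the lower bounds in Theorem 4. Pad the alphabet to $\mathbb F_2^b$ and take $Q_i(w)=\mathbb E(-1)^{D^w(i)}$. A decision tree of depth $q$ has at most $|\Sigma|^q$ leaves, and the indicator of a leaf is a signed average of $q$-parities. So Lemma 6 applies with $t=q$, $M=|\Sigma|^q$ and $\gamma=1-2s$.

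### Proof of Theorem 2(a)

We show that a decoder which tolerates random noise yields polynomials $Q_i$ of degree well below $q$.

Choose $\delta_0\in(0,\delta)$ and $\zeta>0$ such that $p=\frac12-\sqrt{\delta_0(1-\delta_0)}$ satisfies $1/(p+\zeta)\ge\kappa(\delta)-\eta$. On $\mathbb F_2^q$, with the uniform measure, define
$$F(e)=\prod_{l=1}^q\left(\sqrt{1-p}+\sqrt p\,(-1)^{e_l}\right).$$
Since $2\sqrt{p(1-p)}=1-2\delta_0$, the square of a factor is $2(1-\delta_0)$ when $e_l=0$ and $2\delta_0$ when $e_l=1$. Hence $F^2$ is the density of $q$ independent Bernoulli$(\delta_0)$ bits.

The Fourier weight of $F$ is distributed over the degrees as Binomial$(q,p)$. Let $G$ be the part of $F$ of degree at most $(p+\zeta)q$. By Cauchy–Schwarz and Hoeffding's inequality,
$$\|F^2-G^2\|_1\le\|F-G\|_2\,\|F+G\|_2\le2\exp(-\zeta^2q).\tag{1}$$
The function $G^2$ has degree at most $t=2\lfloor(p+\zeta)q\rfloor$. It is nonnegative with mean at most $1$, so each of its Fourier coefficients has absolute value at most $1$.

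Fix $i$ and the decoder's coins. This gives a decision tree $\mathcal T$ with outputs $\pm1$. We may assume that every path queries exactly $q$ distinct coordinates. For an answer sequence $a\in\mathbb F_2^q$, let $j_1(a),\dots,j_q(a)$ be the coordinates queried and $\mathcal T_a$ the output.

Let $\mathcal T(w;e)$ be the output on $w$ when $e_l$ is added to the $l$-th answer. The answer sequence is then $a$ exactly when $e_l=w_{j_l(a)}+a_l$ for all $l$. Therefore
$$\mathbb E_e\big[G(e)^2\,\mathcal T(w;e)\big]=2^{-q}\sum_a\mathcal T_a\,G\big(w_{j_1(a)}+a_1,\dots,w_{j_q(a)}+a_q\big)^2.$$
The right side is a combination of $t$-parities of $w$, with coefficients of total absolute value at most $2^q$. Let $Q_i(w)$ be its average over the decoder's coins.

With $F$ in place of $G$, the left side is the expected output of $\mathcal T$ on $w$ plus independent noise of rate $\delta_0$. If $w$ is $(\delta-\delta_0)/2$-close to $C(x)$, this noisy word is $\delta$-close to $C(x)$ with probability $1-o(1)$. By (1),
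$$(-1)^{x_i}Q_i(w)\ge1-2s-o(1)-2\exp(-\zeta^2q)\ge\frac{1-2s}2$$
for large $q$ and $k$. Lemma 6 gives
$$n\ge k^{1+2/(t-2)-o(1)}\ge k^{1+2/t}\ge k^{1+(\kappa(\delta)-\eta)/q}.\qquad∎$$

### Proof of Theorem 2(b)

Say that $T\subseteq[n]$ *decodes* $i$ if $x_i=\sum_{j\in T}C(x)_j$ for all $x$. Fix $i$ and a set $Z$ of at most $\delta n/2$ coordinates. We find a small decoding set that avoids $Z$.

Choose $x$ uniformly, add independent noise $e$ of rate $\delta/4$ to $C(x)$, and set the coordinates in $Z$ to zero. The resulting word $w$ is $\delta$-close to $C(x)$ with probability $1-o(1)$.

Put $\gamma=(1-2s)/2$. Averaging over the decoder's coins and leaves, we find a set $S\subseteq[n]\setminus Z$ with $|S|\le q$, and a value $a$, such that
$$\big|\mathbb E[(-1)^{x_i}\mid w|_S=a]\big|\ge\gamma.\tag{2}$$
Some subset of $S$ decodes $i$, since otherwise $x_i$ would be independent of $w|_S$. The subsets of $S$ that decode $i$ form an affine space over $\mathbb F_2$. Let $U$ be their intersection. Every other coordinate lies in at most half of them. So one of them, $T$, has size at most $(q+|U|)/2$.

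No linear dependency among the code coordinates in $S$ involves a coordinate of $U$. Indeed, adding such a dependency to $T$ would give a decoding set missing that coordinate. Thus $C(x)|_U$ is uniform and independent of $C(x)|_{S\setminus U}$. It follows that $e|_U$ is independent of $(w|_S,e|_{S\setminus U})$.

Since $x_i=\sum_{j\in T}(w_j+e_j)$ and $U\subseteq T$, the left side of (2) is at most $(1-\delta/2)^{|U|}$. Hence $|U|\le(2/\delta)\ln(1/\gamma)$, and $|T|\le t$ for some integer $t=q/2+O_{\delta,s}(1)$.

Repeat this, taking $Z$ to be the union of the sets found so far. We obtain at least $\delta n/(2t)$ disjoint decoding sets of size at most $t$. Reading a random one shows that $C$ is a $(t,\delta/(8t),1/4)$-LDC. Fact L completes the proof. ∎

## 4. A chain of claims

Fix an integer $d\ge1$ and a constant $\varepsilon\in(0,1/2)$. Constants and $o(1)$ terms in this section may depend on $d$ and $\varepsilon$. Logarithms are binary.

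### 4.1 The walk

Put $m=\lceil\sqrt{\log k}\rceil$ and $h=\lceil k^{1/(md)}\rceil$. Let $\mathbb F$ be a field of characteristic two with $h\log k\le|\mathbb F|<2h\log k$. Then
$$|\mathbb F|=k^{o(1)},\qquad|\mathbb F|^m=k^{1/d+o(1)},\qquad mdh/|\mathbb F|=o(1).$$

Fix $H\subseteq\mathbb F$ of size $h$. Identify the indices $i\in[k]$ with distinct points $(i_1,\dots,i_d)\in(H^m)^d$. Let $P:(\mathbb F^m)^d\to\mathbb F$ be the polynomial of individual degree less than $h$ that satisfies $P(i)=x_i$ and vanishes on the rest of $H^{md}$.

Put $r=\lceil\log(2/\varepsilon)\rceil$ and $\Gamma=\mathbb F_2^r$. Let $\Phi$ be the set of $\mathbb F_2$-linear maps $\mathbb F\to\Gamma$, so $|\Phi|=|\mathbb F|^r=k^{o(1)}$. Fix $\phi_0\in\Phi$ with $\phi_0(1)\neq0$. The *main table* is
$$Y(z,\phi)=\phi(P(z)),\qquad z\in\mathbb F^{md},\ \phi\in\Phi.$$
It has $k^{1+o(1)}$ entries.

To sample a *walk* from $i$, choose independent uniform $u_j\in\mathbb F^m$, $t_j\in\mathbb F\setminus\{0\}$ and $\phi_j\in\Phi$ for $j=1,\dots,d$. For $0\le j\le d$ put
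$$z_j=(i_1+t_1u_1,\ \dots,\ i_j+t_ju_j,\ i_{j+1},\dots,i_d),\qquad v_j=Y(z_j,\phi_j).$$
The value $v_0$ determines $x_i$, and $(z_d,\phi_d)$ is a uniform address in $Y$.

Let $g_j(t)$ be the value of $P$ at the point obtained from $z_{j-1}$ by adding $tu_j$ to block $j$. Then $g_j$ lies in the space $\mathcal G$ of univariate polynomials over $\mathbb F$ of degree at most $mh$.

Let $\Omega=(\mathbb F\setminus\{0\})\times\Phi$. For $g\in\mathcal G$ define $W_g:\Omega\to\Gamma$ by $W_g(t,\phi)=\phi(g(t))$. With $\omega_j=(t_j,\phi_j)$ we have
$$v_{j-1}=\phi_{j-1}(g_j(0)),\qquad v_j=W_{g_j}(\omega_j).\tag{3}$$
For distinct $g,g'\in\mathcal G$ and large $k$,
$$\Pr_\omega[W_g(\omega)=W_{g'}(\omega)]\le\frac{mh}{|\mathbb F|-1}+2^{-r}\le\varepsilon.\tag{4}$$

The *slot* used at level $j$ is $\sigma_j=(j,z_{j-1},u_j,\phi_{j-1})$. For a given message, the slot determines $g_j$. Two properties are essential.

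- The challenge $\omega_j$ is uniform and independent of $\sigma_j$.
- The number of possible slots, over all $i$, is at most $d|\mathbb F|^{md+m}|\Phi|=k^{1+1/d+o(1)}$.

We can therefore afford to store $|\mathbb F|^{O(1)}$ symbols for every slot.

### 4.2 Opening a slot with two queries

**Lemma 7.** Fix $\psi\in\Phi$. There exist:

- sets $\mathcal A,\mathcal B$ of size $|\mathbb F|^{O(1)}$;
- $\mathbb F_2$-vector spaces $L_a$ for $a\in\mathcal A$ and $M_b$ for $b\in\mathcal B$, of dimension $O(1)$;
- $\mathbb F_2$-linear encodings $g\mapsto A_g(a)\in L_a$ and $g\mapsto B_g(b)\in M_b$ of $g\in\mathcal G$;
- for each $\omega\in\Omega$, a distribution on *tests* $(a,b,p,y,y')$, where $p:L_a\to M_b$ and $y,y':L_a\to\Gamma$ are linear.

They have the following properties.

*Completeness.* For every $g$ and every test for $\omega$,
$$p(A_g(a))=B_g(b),\qquad y(A_g(a))=\psi(g(0)),\qquad y'(A_g(a))=W_g(\omega).$$

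*Soundness.* Fix $g$. Call $U\in L_a$ **cheating** if $y(U)\ne\psi(g(0))$ and $y'(U)=W_g(\omega)$. For arbitrary tables $A(a)\in L_a$ and $B(b)\in M_b$, a uniform $\omega$ and a random test for $\omega$,
$$\Pr\big[p(A(a))=B(b)\text{ and }A(a)\text{ is cheating}\big]\le3\varepsilon.$$

*Proof.* **Step 1: constantly many queries.** Let $V_g:\Omega\to\Gamma$ be the constant function with value $\psi(g(0))$. The pairs $(V_g,W_g)$ form a subspace of $\mathbb F_2^{2r|\Omega|}$. Like any subspace, it has a parity circuit of quadratic size.

Apply Fact P with proximity $\varepsilon/(2r)$ and error $\varepsilon$. Let $Z_g\in\mathbb F_2^N$ consist of $V_g$, $W_g$ and their proof. Then $N=|\mathbb F|^{O(1)}$, and $Z_g$ is linear in $g$.

A *seed* $\theta$ consists of $\omega,\omega'\in\Omega$ and the verifier's coins. There are $|\mathbb F|^{O(1)}$ seeds. A seed specifies a list $\tau(\theta)$ of $c=O(1)$ positions: the verifier's queries, the bits of $V(\omega')$, and the bits of $W(\omega)$.

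Let $L_\theta=\{Z_f|_{\tau(\theta)}:f\in\mathcal G\}$. The verifier accepts every view in $L_\theta$. On $L_\theta$, let $y$ return the entry $V(\omega')$ and $y'$ the entry $W(\omega)$. We claim that for every fixed string $Z\in\mathbb F_2^N$,
$$\Pr_\theta\big[Z|_{\tau(\theta)}\text{ is a cheating element of }L_\theta\big]\le2\varepsilon.\tag{5}$$

If the first two parts of $Z$ are $\varepsilon/(2r)$-far from the subspace, the verifier accepts with probability at most $\varepsilon$. Otherwise they differ from some $(V_f,W_f)$ in at most $\varepsilon|\Omega|$ bits. If $f=g$, then $y\ne\psi(g(0))$ with probability at most $\varepsilon$. If $f\ne g$, then by (4), $y'=W_g(\omega)$ with probability at most $2\varepsilon$. This proves (5).

**Step 2: the two tables.** Put $J=\lceil(c/\varepsilon)^2\rceil$. Sample a test as follows.

1. Let $a=(\theta_1,\dots,\theta_{2J})$ consist of independent uniform seeds. Put $L_a=\prod_lL_{\theta_l}$.
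2. For each $l$, choose a uniform $e_l\in[c]$. Let $n_l\in[N]$ be entry $e_l$ of $\tau(\theta_l)$.
3. Choose a uniform $j\in\{0,\dots,J-1\}$, a uniform $j$-subset $I\subseteq[2J]$, and a uniform $l\in[2J]\setminus I$.
4. Put $b=(I,n_I)$, where $n_I=(n_{l'})_{l'\in I}$, and put $M_b=\mathbb F_2^I$. The map $p$ returns bit $e_{l'}$ of component $l'$ for each $l'\in I$. The maps $y,y'$ act on component $l$.

The challenge $\omega$ of the test is the one contained in $\theta_l$, so it is uniform. The distribution for a given $\omega$ is obtained by conditioning.

The honest entries $A_g(a)$ and $B_g(b)$ are the corresponding restrictions of $Z_g$. Linearity, completeness and the size bounds are immediate.

**Step 3: soundness.** Fix the tables $A,B$. For each index $l'$, let $X_{l'}$ be bit $e_{l'}$ of component $l'$ of $A(a)$. For $0\le j\le J$ define
$$K_j=\mathbb E_{|I|=j,\;n_I}\sum_{\xi\in\mathbb F_2^I}\Pr[X_I=\xi\mid n_I]^2\in[0,1].$$
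For $l\notin I$ and $\nu\in\{0,1\}$, put
$$\mu_{\xi,\nu}=\Pr[X_I=\xi,\ X_l=\nu\mid n_I,n_l].$$

Given $I$ and $n_I$, the variables $n_l$ with $l\notin I$ are independent. So the functions
$$\Pr[X_I=\xi\mid n_I,n_l]-\Pr[X_I=\xi\mid n_I],\qquad l\notin I,$$
are the projections of the indicator of $X_I=\xi$ onto mutually orthogonal subspaces. By Bessel's inequality, their squared norms sum to at most $\Pr[X_I=\xi\mid n_I]$.

Sum over $\xi$ and average over the at least $J$ choices of $l$. For each $j<J$ this gives
$$\mathbb E\sum_\xi(\mu_{\xi,0}+\mu_{\xi,1})^2\le K_j+1/J.$$
On the other hand, $\mathbb E\sum_\xi(\mu_{\xi,0}^2+\mu_{\xi,1}^2)=K_{j+1}$. Subtracting, and averaging over $j$, we get
$$\mathbb E\sum_\xi\mu_{\xi,0}\,\mu_{\xi,1}\le\frac12\Big(\frac{K_0-K_J}J+\frac1J\Big)\le\frac1J.$$

For each pair $(b,l)$ define a string $Z_{b,l}\in\mathbb F_2^N$. Its bit at a given position is a value $\nu$ that maximizes $\mu_{B(b),\nu}$ when $n_l$ is that position. Positions that never occur receive the value $0$. Then
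$$\Pr\big[X_I=B(b),\ X_l\ne Z_{b,l}(n_l)\big]=\mathbb E\min_\nu\mu_{B(b),\nu}\le\mathbb E\sqrt{\mu_{B(b),0}\,\mu_{B(b),1}}\le J^{-1/2}.$$

The index $e_l$ is uniform in $[c]$, even given $a$, $b$, $l$ and $X_I$. So the event that $X_I=B(b)$ while component $l$ of $A(a)$ differs from $Z_{b,l}|_{\tau(\theta_l)}$ has probability at most $cJ^{-1/2}\le\varepsilon$.

Finally, $\theta_l$ is independent of $(b,l)$. By (5), $Z_{b,l}|_{\tau(\theta_l)}$ is a cheating element of $L_{\theta_l}$ with probability at most $2\varepsilon$. Adding the two bounds proves the lemma. ∎

## 5. Non-binary codes

### Proof of Theorem 4(b)–(d)

For every slot $\sigma$, store the tables $A_\sigma,B_\sigma$ that Lemma 7 assigns to the slot's polynomial. Here $\psi$ is the last entry of the slot. Append enough copies of $Y$ to form at least half of the codeword. The alphabet has constant size, and the length is $k^{1+1/d+o(1)}$. A received symbol outside its intended vector space is read as zero.

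The full decoder samples a walk. Then, independently for each level $j$, it samples a test $(a_j,b_j,p_j,y_j,y_j')$ for the challenge $\omega_j$. From the received word it reads:

- the entries $U_j=A_{\sigma_j}(a_j)$ and $B_{\sigma_j}(b_j)$, for every $j$;
- the entry $(z_d,\phi_d)$ of a random copy of $Y$, whose value we call $\tilde v_d$.

Write $\tilde v_{j-1}=y_j(U_j)$ for $1\le j\le d$. The two *conditions of level $j$* are
$$p_j(U_j)=B_{\sigma_j}(b_j)\qquad\text{and}\qquad y_j'(U_j)=\tilde v_j.$$
If all conditions hold and $\tilde v_0=\phi_0(\nu)$ for a bit $\nu$, the decoder outputs $\nu$. Otherwise it outputs $\bot$. Perfect completeness follows from (3).

On a word within distance $\delta$ of the codeword, $\tilde v_d\ne v_d$ with probability at most $2\delta$. Suppose that $\tilde v_d=v_d$ and the output is the wrong bit. Then some $j$ has $\tilde v_{j-1}\ne v_{j-1}$ and $\tilde v_j=v_j$. For this $j$, the label $U_j$ is cheating and agrees with the $B$-table.

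Since $\omega_j$ is independent of $\sigma_j$, Lemma 7 bounds this event by $3\varepsilon$ for each $j$. So the full decoder has error at most
$$\varepsilon'=3\varepsilon d+2\delta,$$
which can be made arbitrarily small. It makes $2d+1$ queries, proving (b).

Now let the decoder check only a random subset of the conditions, chosen independently of its other coins. It always reads $U_1$. If each condition is checked with probability at least $f$, the error is at most $1-f+\varepsilon'$. Indeed, outside an event of probability $\varepsilon'$, a wrong value $\tilde v_0$ forces some condition to fail.

For (c), take $d=q/2$. Among the $d$ queries to $B$-tables and the query to $Y$, omit one uniformly at random. Each of these queries occurs in just one condition. So $f=d/(d+1)$, and the error is at most $2/(q+2)+\varepsilon'$.

For (d), put $\ell=\lfloor q/2\rfloor-1$. The stated value of $d$ satisfies $\ell\le d<\ell/(1-s)$. Check the levels in a uniformly random cyclic interval of length $\ell$ in $[d]$. This takes at most $2\ell+2\le q$ queries, including $U_1$. Here $f=\ell/d>1-s$, so the error is at most $s$ when $\varepsilon'$ is small. ∎

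### Proof of Theorem 5

Store the polynomial of each slot as one symbol, of $(mh+1)\log|\mathbb F|=k^{o(1)}$ bits. There are no $B$-tables. For a received polynomial $U$, put $y(U)=\psi(U(0))$ and $y'(U)=W_U(\omega)$. By (4), a fixed $U$ is cheating with probability at most $\varepsilon$.

The preceding proof now applies unchanged, except that a cyclic interval of $\ell$ levels costs at most $\ell+2$ queries. Take $\ell=q-2$. ∎

### Proof of Theorem 4(a)

Let $E$ be Efremenko's binary linear 3-query LDC, of length $N=\exp(k^{o(1)})$. The greedy argument in the proof of Theorem 2(b) gives, for each $i$, a family $\mathcal M_i$ of $\Omega(N)$ disjoint sets of size at most three that decode $i$.

We store two tables.

- For each $i$ and each $T_1,T_2,T_3\in\mathcal M_i$, one symbol lists the bits of $E(x)$ on each of the three sets.
- For each $(j_1,j_2,j_3)\in[N]^3$, one symbol lists the three corresponding bits of $E(x)$.

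Repeat the second table until it forms at least half of the codeword. Symbols have at most nine bits, and the length is $O(kN^3)=\exp(k^{o(1)})$.

The decoder picks independent uniform $T_l\in\mathcal M_i$ and uniform $j_l\in T_l$, for $l=1,2,3$. It reads the corresponding symbol of the first table and of a random copy of the second. If the two symbols agree at each $j_l$, and the three listed sets have the same parity, it outputs that parity. Otherwise it outputs $\bot$.

The second symbol is corrupted with probability $O(\delta)$. A wrong output requires a wrong listed bit in every $T_l$. The chosen positions miss all wrong bits with probability at most $(2/3)^3$. So the error is at most $8/27+O(\delta)\le1/3$ for small $\delta$. ∎

**Remark 8 (success rate).** Take a nonadaptive $(q,\delta,s)$-RLDC. Let $p_j$ be the probability that coordinate $j$ is read when $i$ is uniform. Replace coordinate $j$ by $1+\lfloor np_j/q\rfloor$ copies, and read a random copy. The length at most doubles, and each copy is read with average probability at most $q/n$.

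At radius $\min\{\delta/2,\,1/(600q)\}$, at most $\delta n$ original coordinates have a corrupted copy. So the error is still at most $s$. Moreover, a corrupted copy is read with average probability at most $1/300$. By Markov's inequality, 99% of the message bits are decoded correctly with probability at least $2/3$.

## 6. Binary codes: proof of Theorem 1

Let $R$ be a large constant. Use Section 4 with $d=R^2$ and $\varepsilon=R^{-6}$, so that $r=O(\log R)$. Divide the $d$ levels into $R$ consecutive *segments* of $R$ levels each. We write $L^*$ for the dual of an $\mathbb F_2$-vector space $L$.

### 6.1 The code

Let $\mathcal Y$ be the space of tables $(\phi(P'(z)))_{z,\phi}$, viewed as bit strings, where $P'$ ranges over the polynomials of individual degree less than $h$.

A nonzero $P'$ is nonzero at a $1-o(1)$ fraction of the points. At such a point, $\phi(P'(z))$ is uniform in $\Gamma$ for uniform $\phi$. So $\mathcal Y$ has relative distance $1/2-o(1)$.

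A table belongs to $\mathcal Y$ exactly when its restriction to each axis-parallel line comes from a polynomial of degree less than $h$. There are $k^{1+o(1)}$ lines, and each imposes a system of linear equations on $k^{o(1)}$ bits. So $\mathcal Y$ has a parity circuit of size $k^{1+o(1)}$.

The codeword has three parts.

1. For every slot $\sigma$, the Hadamard encoding of every entry of $A_\sigma$ and $B_\sigma$. These are the bits $\alpha(A_\sigma(a))$ for $\alpha\in L_a^*$, and $\beta(B_\sigma(b))$ for $\beta\in M_b^*$.
2. The proof from Fact P that $Y\in\mathcal Y$, with proximity $1/(Rr)$ and error $1/R$.
3. Copies of $Y$, of total length $\Theta(\log k)$ times that of the other parts.

The code is $\mathbb F_2$-linear and has length $k^{1+1/d+o(1)}$. The copies of $Y$ form a $1-o(1)$ fraction of it.

### 6.2 The decoder

Each bit of $Y$ is read from its own independently chosen random copy. This defines a virtual table $\tilde Y$, independent of the decoder's other coins.

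The decoder first runs the verifier of Fact P on $\tilde Y$. It then samples a walk and a test for each level, as in Section 5. It reads
$$\tilde v_j=\tilde Y(z_j,\phi_j)\qquad\text{for }j=0,R,2R,\dots,d.$$
These steps take $O(R\log^2R)$ queries.

Let $\tilde A_j:L_{a_j}^*\to\mathbb F_2$ and $\tilde B_j:M_{b_j}^*\to\mathbb F_2$ be the received Hadamard blocks selected at level $j$.

A **single check** of the segment with levels $j_0+1,\dots,j_1$ works as follows. Choose independent uniform $\lambda_{j_0},\dots,\lambda_{j_1}\in\Gamma^*$. For each level $j$ of the segment, choose independent uniform $\alpha_j\in L_{a_j}^*$ and $\beta_j\in M_{b_j}^*$, and put
$$\gamma_j=\beta_j\circ p_j+\lambda_{j-1}\circ y_j+\lambda_j\circ y_j'\in L_{a_j}^*.$$
Then verify that
$$\lambda_{j_0}(\tilde v_{j_0})+\lambda_{j_1}(\tilde v_{j_1})+\sum_{j=j_0+1}^{j_1}\Big(\tilde A_j(\alpha_j)+\tilde A_j(\alpha_j+\gamma_j)+\tilde B_j(\beta_j)\Big)=0.\tag{6}$$
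This takes $3R$ queries.

A **double check** verifies (6) twice. It uses the same tests and the same $\alpha_j$ both times, but fresh $\beta_j$ and $\lambda_j$. This takes $5R$ queries.

Put $R'=\lceil(2-4s)R\rceil+16$. Since $s>1/4$, we have $R'\le R$ for large $R$. The decoder applies a double check to a uniformly random set of $R'$ segments, and a single check to the others. If the verifier and all checks accept, and $\tilde v_0=\phi_0(\nu)$ for a bit $\nu$, it outputs $\nu$. Otherwise it outputs $\bot$.

The decoder is nonadaptive. Its number of queries is at most
$$3R^2+2RR'+O(R\log^2R)=(7-8s)R^2+O(R\log^2R).\tag{7}$$

On a codeword, the $j$-th summand of (6) equals $\lambda_{j-1}(v_{j-1})+\lambda_j(v_j)$. The sum telescopes, so completeness is perfect.

### 6.3 Soundness of one segment

Fix the message, the index $i$ and the received word. Define the Fourier coefficients
$$\hat A_j(U)=\mathbb E_\alpha(-1)^{\tilde A_j(\alpha)+\alpha(U)},\qquad\hat B_j(V)=\mathbb E_\beta(-1)^{\tilde B_j(\beta)+\beta(V)}.$$
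By Parseval's identity, $\hat A_j^2$ and $\hat B_j^2$ are probability distributions on $L_{a_j}$ and $M_{b_j}$.

By (3), a label $U$ is cheating at level $j$ when $y_j(U)\ne v_{j-1}$ and $y'_j(U)=v_j$. Put
$$\Delta_j=\sum_{U\text{ cheating}}\hat A_j(U)^2\,\hat B_j(p_jU)^2,\qquad\Delta=\sum_{j=1}^d\sqrt{\Delta_j}.$$
These quantities depend on the walk and the tests.

For a fixed slot, form random tables $A,B$ by drawing every entry independently from the squared Fourier coefficients of its received block. Then $\mathbb E[\Delta_j\mid\sigma_j]$ is exactly the probability bounded in Lemma 7, averaged over these tables. Hence $\mathbb E\Delta_j\le3\varepsilon$, and
$$\mathbb E\Delta\le d\sqrt{3\varepsilon}\le2/R.\tag{8}$$

Now fix $\tilde Y$, the walk and the tests. Call a segment **critical** if $\tilde v_{j_0}\ne v_{j_0}$ and $\tilde v_{j_1}=v_{j_1}$.

**Lemma 9.** A critical segment passes a single check with probability at most $\frac12+\Delta$. It passes a double check with probability at most $\frac14+\Delta$.

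*Proof.* Let $\chi$ be $-1$ raised to the left side of (6). Let $\chi'$ be the same quantity for the second equation of a double check. The two acceptance probabilities are
$$\frac{1+\mathbb E\chi}2\qquad\text{and}\qquad\frac{1+2\,\mathbb E\chi+\mathbb E\chi\chi'}4.$$

Call a sequence $(U_j)_{j_0<j\le j_1}$, with $U_j\in L_{a_j}$, *linked* if
$$y_{j_0+1}(U_{j_0+1})=\tilde v_{j_0},\qquad y_j'(U_j)=y_{j+1}(U_{j+1})\ \ (j_0<j<j_1),\qquad y'_{j_1}(U_{j_1})=\tilde v_{j_1}.$$
We use the identity
$$\mathbb E_\alpha(-1)^{\tilde A_j(\alpha)+\tilde A_j(\alpha+\gamma)}=\sum_U\hat A_j(U)^2(-1)^{\gamma(U)}.$$
Apply it at each level to expand $\mathbb E\chi$ as a sum over sequences $(U_j)$. Averaging over $\beta_j$ produces the factor $\hat B_j(p_jU_j)$. Averaging over the $\lambda_j$ produces the indicator that the sequence is linked. Thus
$$\mathbb E\chi=\sum_{\text{linked}}\ \prod_j\hat A_j(U_j)^2\,\hat B_j(p_jU_j).$$

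In $\chi\chi'$ the two occurrences of $\tilde A_j(\alpha_j)$ cancel. Apply the identity with $\gamma=\gamma_j+\gamma_j'$, where $\gamma_j'$ comes from the second equation. The same calculation gives
$$\mathbb E\chi\chi'=\sum_{\text{linked}}\ \prod_j\hat A_j(U_j)^2\,\hat B_j(p_jU_j)^2.$$

In a critical segment, a linked sequence starts with a false value and ends with a true one. So it contains a cheating label. Take a union bound over the level of that label, and sum freely over the other labels using Parseval's identity and $|\hat B|\le1$. Both expectations are then at most
$$\sum_j\ \sum_{U\text{ cheating}}\hat A_j(U)^2\,|\hat B_j(p_jU)|\le\sum_j\sqrt{\Delta_j}\le\Delta$$
in absolute value. The first inequality is Cauchy–Schwarz. ∎

### 6.4 Soundness of the decoder

Suppose the received word is $1/4$-close to the codeword. The expected relative distance of $\tilde Y$ from $Y$ is at most $1/4+o(1)$. The bits of $\tilde Y$ are chosen independently, so this distance is at most $1/3$ except with probability $o(1)$. Fix such a $\tilde Y$. It is at distance at least $1/6-o(1)$ from every other member of $\mathcal Y$.

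If $\tilde Y$ is $1/(Rr)$-far from $Y$, it is therefore $1/(Rr)$-far from $\mathcal Y$. The verifier then accepts with probability at most $1/R$.

Otherwise, at most a $1/R$ fraction of the $r$-bit entries of $\tilde Y$ are wrong. So $\tilde v_d=v_d$ except with probability $1/R$. A wrong output requires $\tilde v_0\ne v_0$. If $\tilde v_0\ne v_0$ and $\tilde v_d=v_d$, some segment is critical.

The first critical segment is determined by $\tilde Y$ and the walk. It therefore receives a double check with probability $R'/R$. By Lemma 9 and (8), the probability of a wrong output is at most
$$\frac1R+\Big(\frac12-\frac{R'}{4R}\Big)+\frac2R\le s-\frac1R.$$

Including the $o(1)$ term, the error is at most $s$ for large $R$ and $k$.

Finally, given $q$, choose the largest $R$ for which the bound (7) is at most $q$. Then $q/d\to7-8s$ as $q\to\infty$. So for large $q$, and then for large $k$,
$$n=k^{1+1/d+o(1)}\le k^{1+(7-8s+\eta)/q}.\qquad∎$$

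## References

- [AGKM23] O. Alrabiah, V. Guruswami, P. Kothari, P. Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. STOC 2023.
- [AS21] V. Asadi, I. Shinkar. Relaxed locally correctable codes with improved parameters. ICALP 2021.
- [BBC+23] A. Block, J. Blocki, K. Cheng, E. Grigorescu, X. Li, Y. Zheng, M. Zhu. On relaxed locally decodable codes for Hamming and insertion-deletion errors. CCC 2023.
- [BGHSV06] E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J. Comput., 2006.
- [BHKL25] A. Basu, J.-T. Hsieh, P. Kothari, A. Lin. Improved lower bounds for all odd-query locally decodable codes. arXiv:2411.14361.
- [CLM26] K. Cheng, X. Li, S. Mao. When relaxation does not help: RLDCs with small soundness yield LDCs. arXiv:2603.03717.
- [DGL23] M. Dall'Agnol, T. Gur, O. Lachish. A structural theorem for local algorithms with applications to coding, testing, and verification. arXiv:2010.04985.
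- [DH13] I. Dinur, P. Harsha. Composition of low-error 2-query PCPs using decodable PCPs. SIAM J. Comput., 2013.
- [Efr12] K. Efremenko. 3-query locally decodable codes of subexponential length. SIAM J. Comput., 2012.
- [FK00] U. Feige, J. Kilian. Two-prover protocols: low error at affordable rates. SIAM J. Comput., 2000.
- [GGS25] G. Goldberg, T. Gur, S. Saraogi. Nearly tight lower bounds for relaxed locally decodable codes via robust daisies. arXiv:2511.21659.
- [GGS26] G. Goldberg, T. Gur, S. Saraogi. Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz–Thompson estimator. arXiv:2611.04678.
- [GKMM25] E. Grigorescu, V. Kumar, P. Manohar, G. Mon. Relaxed vs. full local decodability with few queries: equivalence and separations for linear codes. arXiv:2511.02633.
- [GL19] T. Gur, O. Lachish. A lower bound for relaxed locally decodable codes. arXiv:1904.08112.
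- [GMWZ25] T. Gur, D. Minzer, G. Weissenberg, K. Z. Zheng. 3-query RLDCs are strictly stronger than 3-query LDCs. arXiv:2512.12960.
- [Gol24] O. Goldreich. On the relaxed LDC of BGHSV: a survey that corrects the record. ECCC, 2024.
- [Hås01] J. Håstad. Some optimal inapproximability results. J. ACM, 2001.
- [JM25] O. Janzer, P. Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. arXiv:2411.14276.
- [KdW04] I. Kerenidis, R. de Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. J. Comput. Syst. Sci., 2004.
- [KT00] J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
- [LFKN92] C. Lund, L. Fortnow, H. Karloff, N. Nisan. Algebraic methods for interactive proof systems. J. ACM, 1992.
- [MR10] D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. J. ACM, 2010.
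- [ST00] A. Samorodnitsky, L. Trevisan. A PCP characterization of NP with optimal amortized query complexity. STOC 2000.
- [vD98] W. van Dam. Quantum oracle interrogation: getting all information for almost half the price. FOCS 1998.
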